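\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\A}{\mathcal{A}}
\newcommand{\Ab}{\overline{\mathcal{A}}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Sbar}{\overline{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\CHop}{\mathsf{CH}^{\mathsf{op}}}
\newcommand{\RH}{\mathsf{RH}}
\newcommand{\IC}{\mathsf{IC}}
\newcommand{\IH}{\mathit{IH}}
\newcommand{\taut}{\mathsf{taut}}
\DeclareMathOperator{\lcm}{lcm}
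\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sp}{Sp}

\title{Boundary vanishing and tautological projection for Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\baselineskip=16pt

\begin{abstract}
Canning, Molcho, Oprea, and Pandharipande proved that $\lambda_g$ vanishes
rationally on the boundary of every toroidal compactification of $\A_g$, and
used the vanishing to define a tautological projection. We sharpen their theorem
and extend it to all Shimura varieties. In the integral operational Chow ring of
the boundary, $\lambda_g$ has order exactly $\lcm\{n:\varphi(n)\leq g\}$ in
characteristic $0$. We find the order of every $\lambda_j$ on every closed torus
rank locus, over any field, for both abelian varieties and curves.

For an arbitrary Shimura variety, we show that the Chern classes of automorphic
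bundles descend to the operational Chow ring of the Baily--Borel
compactification, and we calculate their restrictions to the boundary. In
cohomology, we determine exactly which tautological classes vanish on the
boundary and which vanish on the interior, also for partial compactifications.
The two ideals are orthogonal complements, and a tautological projection results.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The Hodge bundle on the boundary}
Let $\A_g$ be the moduli stack of principally polarized abelian varieties of
dimension $g$ over a field $k$. A toroidal compactification $\Ab_g$ carries a
semiabelian scheme \cite{FC}, whose cotangent bundle along the zero section is
the Hodge bundle $\mathbb E$. Let $\lambda_j=c_j(\mathbb E)$, and let
$$\Ab_g^{\geq m}\subset\Ab_g$$
be the closed locus where the torus rank is at least $m$. The boundary is
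$\Ab_g^{\geq 1}$. We write $\CHop$ for the operational Chow ring. Coefficients
are rational unless indicated. The following is the main result of \cite{CMOP}.

\begin{thm}[Canning--Molcho--Oprea--Pandharipande]\label{cmop}
For every toroidal compactification, $\lambda_g$ restricts to $0$ in
$\CHop(\Ab_g\smallsetminus\A_g)$. More generally, $\lambda_j$ restricts to $0$ in
$\CHop(\Ab_g^{\geq m})$ for $j>g-m$.
\end{thm}

Cycles on $\A_g$ can therefore be integrated against multiples of $\lambda_g$.
Combined with van der Geer's calculation \cite{vdg} of the tautological ring, the
integrals define the tautological projection
$\CH^*(\A_g)\to\mathsf R^*(\A_g)$ of \cite{CMOP}.

We strengthen Theorem \ref{cmop} in two directions. Theorem \ref{order} is its
optimal integral form. Theorems \ref{descent} and \ref{ideals} extend the
vanishing and the projection to every Shimura variety.

\subsection{The order of the top Chern class}
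An integral polynomial $c$ in Chern classes on a stack $X$ vanishes in
$\CHop(X,\zz)$ if $c\cap[V]=0$ in the integral Chow group of $V$ for every
integral $k$-scheme $V$ of finite type mapping to $X$. For $i\geq1$, let
$$d_i=\prod_{(p-1)\,|\,i}p^{\,1+v_p(i)}\,,$$
where $p$ runs over the primes invertible in $k$. In characteristic $0$, we have
$d_i=2$ for odd $i$, and $d_i$ is the denominator of $B_i/i$ for even $i$.

\begin{thm}\label{order}
Let $\Ab_g$ be any toroidal compactification over any field $k$.
\begin{enumerate}
\item[\textnormal{(i)}] The order of $\lambda_g$ in
$\CHop(\Ab_g\smallsetminus\A_g,\zz)$ is exactly
$$\lcm\,\{\,n\geq 1\ :\ \varphi(n)\leq g,\ n\text{ invertible in }k\,\}\,,$$
where $\varphi$ is Euler's function.
\item[\textnormal{(ii)}] For $1\leq m\leq g$ and $g-m<j\leq g$, the order of
$\lambda_j$ in $\CHop(\Ab_g^{\geq m},\zz)$ is exactly
$$\lcm\,(d_{j-g+m},\,d_{j-g+m+1},\,\ldots,\,d_j)\,.$$
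For $j\leq g-m$, the order is infinite.
\item[\textnormal{(iii)}] For $g\geq2$, the orders are the same on the locus
$\Mb_g^{\geq m}\subset\Mb_g$ of stable curves whose dual graph has first Betti
number at least $m$.
\end{enumerate}
\end{thm}

In characteristic $0$, the orders in (i) for $g=1,\ldots,8$ are
$$2,\ 12,\ 12,\ 120,\ 120,\ 2520,\ 2520,\ 5040\,.$$
The upper bounds hold for all semiabelian schemes, with no polarization, see
Proposition \ref{upper}. The order of $\lambda_g$ on the \emph{interior} $\A_g$
was recently determined by Bishop and Zeng \cite{BZ}. It equals $2d_{2g}$ in
characteristic $0$ for $g\geq 2$. We do not use their result.

\subsection{Boundary vanishing for Shimura varieties}\label{setup}
Let $G$ be a connected semisimple group over $\qq$ whose symmetric space $D$ is
Hermitian, with compact dual $D\subset\check D$. Let $G(\qq)_+$ be the stabilizer
of $D$ in $G(\qq)$, and let $\Gamma\subset G(\qq)_+$ be a neat{\footnote{With
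rational coefficients, vanishing can be tested on a finite cover, so neatness is
no restriction.}} arithmetic subgroup. By a Shimura variety, we mean the complex
variety
$$S=\Gamma\backslash D\,.$$
No restriction is placed on the type of $G$. Every toroidal compactification
maps to the Baily--Borel compactification,
$$\pi:\Sbar\to S^*\,.$$
We call $\Sbar$ \emph{nonsingular} if it is smooth and projective with simple
normal crossings boundary. Such compactifications are cofinal \cite{AMRT,Pink}.

The equivariant Chow ring
$$\mathsf C^*(G)=\CH^*_{G_\cc}(\check D)$$
is generated by the Chern classes of homogeneous vector bundles. It surjects onto
$H^*(\check D)$ and is unchanged by isogenies of $G$, see \cite{EG}. A
homogeneous bundle determines an automorphic bundle on $S$, which extends
canonically to $\Sbar$, compatibly with refinement \cite{Mum,Har}. Taking Chern
classes gives a homomorphism
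$$\tau_{\Sbar}:\mathsf C^*(G)\to\CHop(\Sbar)\,,$$
whose image is the tautological ring \cite{WZ}.

The boundary of $S^*$ is stratified by Shimura varieties
$S_F=\Gamma_F\backslash F$, where $F$ runs over the proper rational boundary
components of $D$ modulo $\Gamma$. Each inclusion extends to a finite map
$j_F:S_F^*\to S^*$. The domain $F$ belongs to a semisimple group $G_F$, and there
is an equivariant embedding of compact duals, recalled in Section \ref{bdry}:
$$\iota_F:\check F\to\check D\,,\ \ \ \ \res_F:\mathsf C^*(G)\to\mathsf C^*(G_F)\,.$$
Here, $\res_F$ is the equivariant pullback by $\iota_F$.

\begin{thm}\label{descent}
The following hold for every Shimura variety $S$ and all $f\in\mathsf C^*(G)$.
\begin{enumerate}
\item[\textnormal{(i)}] There is a unique homomorphism
$\tau_{S^*}:\mathsf C^*(G)\to\CHop(S^*)$ with $\pi^*\circ\tau_{S^*}=\tau_{\Sbar}$
for all toroidal compactifications.
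\item[\textnormal{(ii)}] For every $F$, we have
$j_F^*\,\tau_{S^*}(f)=\tau_{S_F^*}(\res_Ff)$.
\item[\textnormal{(iii)}] On every toroidal compactification, $\tau_{\Sbar}(f)$
vanishes in the operational Chow ring of $\pi^{-1}(j_F(S_F^*))$ if and only if
$\tau_{S_F^*}(\res_Ff)=0$. In particular,
$$\res_Ff=0\ \text{ for all maximal }F\ \ \implies\ \
\tau_{\Sbar}(f)\big|_{\Sbar\smallsetminus S}=0\,.$$
\end{enumerate}
\end{thm}

For $G=\Sp_{2g}$ and $F$ of genus $g-m$, the Hodge bundle pulls back under
$\iota_F$ to $\mathbb E_{g-m}\oplus\mathcal O^{m}$. Theorem \ref{cmop} over $\cc$
is therefore a special case of (iii).

Chern classes of automorphic bundles were lifted to the complex cohomology of
$S^*$ by Goresky and Pardon \cite{GP}, and $\ell$-adic lifts are studied in
\cite{EH}. A lift to the operational Chow ring was found by van der Geer and
Looijenga \cite{GL} for $\A_g$ in characteristic $p$, using Ekedahl--Oort strata.
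Part (i) provides the Chow lift in characteristic $0$ for all $G$.

\subsection{Tautological projection for Shimura varieties}
Let $\Sbar$ be nonsingular. By \cite{Mum}, the map $\tau_{\Sbar}$ induces an
injection
$$\tau:H^*(\check D)\to H^*(\Sbar)\,.$$
Let $\F$ be a $G(\qq)_+$-stable set of proper rational boundary components for
which $Z=\bigcup_{F\in\F}S_F$ is closed in $S^*$. We set
$$\partial^\F=\pi^{-1}(Z)\,,\ \ \ \ S^\F=\Sbar\smallsetminus\partial^\F\,.$$
If $\F$ consists of all proper components, then $S^\F=S$. Let
$\RH^*(S^\F)\subset H^*(S^\F)$ be the image of $H^*(\check D)$. We define two
ideals of $H^*(\check D)$,
$$\mathsf I_\F=\bigcap_{F\in\F}\ker(\iota_F^*)\,,\ \ \ \
\mathsf J_\F=\sum_{F\in\F}\operatorname{im}(\iota_{F*})\,.$$

\begin{thm}\label{ideals}
Let $\alpha\in H^*(\check D)$.
\begin{enumerate}
\item[\textnormal{(i)}] $\tau(\alpha)$ vanishes in $H^*(\partial^\F)$ if and only
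if $\alpha\in\mathsf I_\F$.
\item[\textnormal{(ii)}] $\tau(\alpha)$ vanishes in $H^*(S^\F)$ if and only if
$\alpha\in\mathsf J_\F$. Hence,
$$\RH^*(S^\F)\cong H^*(\check D)/\mathsf J_\F\,.$$
\item[\textnormal{(iii)}] Integration over $\Sbar$ induces a perfect pairing
$\RH^*(S^\F)\times\mathsf I_\F\to\qq$.
\end{enumerate}
\end{thm}

Several cases of (ii) are known. For $S^\F=S$ and congruence $\Gamma$, the kernel
of $H^*(\check D)\to H^*(S)$ was determined in a different form by Franke
\cite{Fr}, using Eisenstein series. For $\A_g$, statement (ii) holds in Chow: by
\cite{vdg} for the interior, and by Bae, Feusi, Iribar L\'opez, and Molcho
\cite{BFIM} for the partial compactifications. Hilbert modular varieties in
characteristic $p$ are treated by Cooper \cite{Co}.

For $\gamma\in\CH^*(S^\F)$ and $\delta\in\mathsf I_\F$, let
$$\langle\gamma,\delta\rangle=\int_{\Sbar}\overline\gamma\cdot\tau(\delta)\,,$$
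where $\overline\gamma$ is any extension of $\gamma$. By (i), $\tau(\delta)$ lifts
to $H_c^*(S^\F)$, so the integral depends only on the cohomology class
$[\gamma]\in H^*(S^\F)$. Part (iii) allows the following definition.

\begin{definition}
The \emph{tautological projection} of $\gamma\in\CH^*(S^\F)$ is the class
$\taut(\gamma)\in\RH^*(S^\F)$ determined by
$\langle\taut(\gamma),\delta\rangle=\langle\gamma,\delta\rangle$ for all
$\delta\in\mathsf I_\F$.
\end{definition}

\noindent$\bullet$ If $[\gamma]$ is tautological, then $\taut(\gamma)=[\gamma]$.
Every algebraic cohomology class thus splits canonically into a tautological part
and a part orthogonal to $\mathsf I_\F$.

\vspace{3pt}
\noindent$\bullet$ For $S^\F=S$, the projection is independent of $\Sbar$, by the
projection formula on a common refinement. For $\A_g$, we recover the operator of
\cite{CMOP}.

\vspace{3pt}
\noindent$\bullet$ By (iii), $\mathsf I_\F$ is the dualizing module of
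$\RH^*(S^\F)$. The ring is therefore Gorenstein if and only if $\mathsf I_\F$ is
principal. In general, no single class can play the role of $\lambda_g$.

\subsection{Examples}
The two ideals are calculated by Schubert calculus. In each case below,
$\iota_F^*$ is surjective, so $\mathsf J_\F$ is generated by the class
$[\check F]$ of a maximal $F\in\F$.

\vspace{3pt}
\noindent$\bullet$ For $\Sp_{2g}$ and the locus of torus rank at least $m$,
$$\mathsf I_\F=(\lambda_{g-m+1},\ldots,\lambda_g)\,,\ \ \ \
\mathsf J_\F=(\lambda_{g-m+1}\cdots\lambda_g)\,.$$

\noindent$\bullet$ Let $G=\operatorname{Res}_{K/\qq}\Sp_{2n}$ with $K$ totally
real of degree $e$, and let $g=ne$. The Hodge bundle splits into bundles
$\mathbb E_1,\ldots,\mathbb E_e$ of rank $n$. By Theorem \ref{descent},
\emph{each} factor of $\lambda_g=c_n(\mathbb E_1)\cdots c_n(\mathbb E_e)$ vanishes
on the boundary in Chow. For the full boundary,
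$$\mathsf I_\F=(c_n(\mathbb E_1),\ldots,c_n(\mathbb E_e))\,,\ \ \ \
\mathsf J_\F=(\lambda_g)\,.$$

\noindent$\bullet$ Let $G=\mathrm{SU}(p,q)$ be defined by an isotropic Hermitian
form over an imaginary quadratic field. Then $\check D=\mathsf G(p,p+q)$, with
universal bundles $\mathsf S$ and $\mathsf Q$, and
$\check F=\mathsf G(p-1,p+q-2)$. Both $c_p(\mathsf S)$ and $c_q(\mathsf Q)$ vanish
on the boundary in Chow. For the full boundary,
$$\mathsf I_\F=(c_p(\mathsf S),\,c_q(\mathsf Q))\,,\ \ \ \
\mathsf J_\F=(c_p(\mathsf S)\,c_{q-1}(\mathsf Q))\,.$$

Theorems \ref{order} and \ref{descent} are statements in Chow, but we prove
Theorem \ref{ideals} only in cohomology. Wedhorn and Ziegler \cite{WZ} conjecture
that $\tau_{\Sbar}$ factors through $H^*(\check D)$ already in Chow. By Theorem
\ref{descent}(iii), their conjecture for the varieties $S_F$ implies Theorem
\ref{ideals}(i) in Chow. The conjecture is trivial for a point and holds for
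$\Sp_{2n}$ by \cite{vdg,EV}. So Theorem \ref{ideals}(i) holds in Chow for Siegel
and Hilbert modular varieties, for ball quotients, and for the varieties attached
to rational quadratic forms of signature $(2,n)$. We leave the general case open.

\vspace{6pt}
\noindent{\bf Question A.} {\em Does Theorem \ref{ideals} hold in the rational
Chow ring for every Shimura variety?}

\section{The order of the Hodge classes on the boundary}

\subsection{Overview}
All Chow groups in this section are integral. The upper bound in Theorem
\ref{order} is obtained from the maximal torus of a semiabelian scheme, in place
of the residue map of \cite{CMOP}. An approach to Theorem \ref{cmop} by rigidity
was suggested by Moonen, as recorded in the acknowledgments of \cite{CMOP}. The
lower bound comes from the families of nodal curves constructed in Section
\ref{test}.

\subsection{Chern classes of tori}
For a smooth group scheme $\mathcal G\to V$, let $\omega_{\mathcal G}$ be the
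cotangent bundle along the zero section. The following bound is essentially known:
see Eckmann--Mislin \cite{EM} for rational representations in group cohomology,
and Fulton--MacPherson \cite{FM} for permutation bundles. We give a proof valid
over every field.

\begin{lem}\label{tori}
Let $T$ be a torus over a normal integral $k$-scheme $V$ of finite type. Then
$d_i\,c_i(\omega_T)$ annihilates $\CH_*(V)$ for all $i\geq1$.
\end{lem}

\begin{proof}
Since $V$ is normal, $T$ is split by a finite \'etale Galois cover $V'\to V$
\cite[X.5.16]{SGA3}. Let $\Pi$ be the Galois group and $X$ the character lattice.
Then $\omega_T$ is the bundle associated to the representation $X\otimes k$.

It suffices to prove the claim after localizing at each prime $p$. Pullback to a
finite \'etale cover of degree prime to $p$ is then injective, so we may assume
that $\Pi$ is a $p$-group. If $p=\operatorname{char}k$, all composition factors of
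$X\otimes k$ are trivial, and $c_i(\omega_T)=0$.

Let $p\neq\operatorname{char}k$. Reduction of lattices \cite[Section 15.2]{Ser}
and the associated bundle construction give homomorphisms of Grothendieck rings
$$R_\qq(\Pi)\to R_k(\Pi)\to K^0(V)$$
which commute with exterior powers, and hence with the Adams operations $\psi^a$.
The character of $X\otimes\qq$ is rational, so $\psi^a[\omega_T]=[\omega_T]$ for
$a$ prime to $p$. By the splitting principle,
$c_i(\psi^a[\omega_T])=a^ic_i(\omega_T)$. Taking $a$ to be a primitive root modulo
$p$, we find that $c_i(\omega_T)$ vanishes locally at $p$ unless $(p-1)\,|\,i$.

It remains to prove $p\,i\,c_i(\omega_T)=0$. Let $s_l$ be the sum of the
$l^{\text{th}}$ powers of the Chern roots. By Newton's identity
$$i\,c_i=\sum_{l=1}^i(-1)^{l-1}c_{i-l}\,s_l\,,$$
we need only show $p\,s_l(\omega_T)=0$ for $l\geq1$. The class $s_l$ is additive.
By the Ritter--Segal theorem \cite{Seg}, every rational representation of a
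$p$-group is an integral combination of permutation representations. We may
therefore replace $\omega_T$ by the direct image of the structure sheaf under
$V'/\Pi'\to V$ for a subgroup $\Pi'\subset\Pi$.

Since $\Pi$ is a $p$-group, $V'/\Pi'\to V$ is a tower of Galois covers of degree
$p$. Let $h:W_1\to W_2$ be one step, and let $\E$ be a bundle on $W_1$. Then
$h^*h_*\E$ is the sum of the $p$ Galois conjugates of $\E$. For
$\alpha\in\CH_*(W_2)$, we obtain
$$p\,s_l(h_*\E)\cap\alpha=h_*\big(s_l(h^*h_*\E)\cap h^*\alpha\big)
=h_*\big(p\,s_l(\E)\cap h^*\alpha\big)\,.$$
The claim follows by induction along the tower, starting from
$s_l(\mathcal O)=0$.
\end{proof}

\begin{prop}\label{upper}
Let $\mathcal G\to V$ be a semiabelian scheme of relative dimension $g$ over an
integral $k$-scheme of finite type, with generic torus rank at least $m$. For
$g-m<j\leq g$,
$$\lcm(d_{j-g+m},\ldots,d_j)\cdot c_j(\omega_{\mathcal G})\cap[V]=0\,.$$
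\end{prop}

\begin{proof}
Normalization is finite of degree $1$, so we may assume $V$ is normal. Over a
normal base, a subtorus of a semiabelian scheme defined on a dense open set
extends to a closed subtorus \cite[Proposition I.2.9]{FC}. The maximal torus of the
generic fiber thus extends to $T\subset\mathcal G$, and we have an exact sequence
of vector bundles
$$0\to\mathcal K\to\omega_{\mathcal G}\to\omega_T\to0\,,\ \ \ \
\operatorname{rank}\mathcal K\leq g-m\,.$$
Hence,
$c_j(\omega_{\mathcal G})=\sum_{i=j-g+m}^{j}c_i(\omega_T)\,c_{j-i}(\mathcal K)$,
and Lemma \ref{tori} applies to every term.
\end{proof}

\subsection{Test families}\label{test}

\begin{prop}\label{lower}
Let $1\leq i\leq j\leq g$, and let $q>1$ be a prime power dividing $d_i$. There is
a family of connected nodal curves of genus $g$ over an integral $k$-scheme $V$ of
finite type such that all dual graphs have first Betti number at least $i+g-j$, and
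$\lambda_j\cap[V]$ has order $q$.
\end{prop}

\begin{proof}
Let $p$ be the prime dividing $q$. Since $q\,|\,d_i$, we have $i=a\,\varphi(q)$ for
an integer $a$. We may replace $k$ by a finite extension over which the choices
below are defined.

Let $\mu_q$ act on $\pp^1$ by scaling, and let $\Omega\subset\mathbb G_m$ be a
union of $a$ orbits. For each $\mu_p$-orbit $o\subset\Omega$, take a further copy
$\pp^1_o$ of $\pp^1$ and glue it to the original copy at the $p$ points of $o$. The
resulting curve $C$ has rational components and arithmetic genus
$$aq-aq/p=i\,.$$
The action extends to $C$, with $\zeta\in\mu_q$ mapping $\pp^1_o$ to
$\pp^1_{\zeta o}$ by multiplication by $\zeta$. The points $0$ and $\infty$ of the
original copy are smooth and fixed. Taking residues at $\Omega$ gives
$$H^0(C,\omega_C)=\ker\big(k[\Omega]\to k[\Omega/\mu_p]\big)\,,$$
which is the sum of $a$ copies of each faithful character of $\mu_q$.

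The variety $L=(\mathbb A^{i+1}\smallsetminus0)/\mu_q$ is the complement of the
zero section in $\mathcal O_{\pp^i}(-q)$, so
$$\CH^*(L)=\zz[x]/(qx,\,x^{i+1})\,,$$
where $x$ is the Chern class of a faithful character. Twisting $C$ by the
$\mu_q$-torsor over $L$ yields a family $\mathcal C\to L$ with sections $0$ and
$\infty$. We will also use a general pencil of plane cubics, with a base point as
section. It is a family of pointed stable curves of genus $1$ over $\pp^1$ with
Hodge bundle $\mathcal O(1)$.

Let $V=L\times(\pp^1)^{j-i}$, with hyperplane classes $h_1,\ldots,h_{j-i}$. To a
constant $\pp^1$, attach at distinct points the family $\mathcal C$ along $0$, the
$j-i$ pencils, and $g-j$ constant nodal cubics. The genus is $g$, and the Betti
numbers are at least $i+g-j$. We have
$$c(\mathbb E)=\prod_{u\in(\zz/q)^\times}(1+ux)^a\cdot\prod_{s=1}^{j-i}(1+h_s)\,,
\ \ \ \
\lambda_j=\Big(\prod_{u}u\Big)^{a}\,x^i\,h_1\cdots h_{j-i}\,.$$
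By the projective bundle formula, the last class has order $q$.
\end{proof}

\begin{rem}\label{infinite}
If we omit $\mathcal C$ and use $j$ pencils and $g-j$ nodal cubics, then
$\lambda_j=h_1\cdots h_j$ has infinite order on $(\pp^1)^j$.
\end{rem}

\subsection{Proof of Theorem \ref{order}}
Part (i) is the case $m=1$ and $j=g$ of (ii), since a prime power $q$ invertible in
$k$ divides $d_i$ exactly when $\varphi(q)\,|\,i$. The upper bounds in (ii) and
(iii) follow from Proposition \ref{upper}, applied to the universal semiabelian
scheme and to the generalized Jacobian.

Stabilization changes neither the Hodge bundle nor the Betti number. For
$j-g+m\leq i\leq j$ and $g\geq2$, the families of Proposition \ref{lower} therefore
give maps
$$V\to\Mb_g^{\geq m}\,.$$
They show that $d_i$ divides the order of $\lambda_j$. Together with Remark
\ref{infinite}, we obtain (iii). For $g=1$, we mark the section $\infty$ and obtain
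(ii) from $\Ab_1=\Mb_{1,1}$.

For $g\geq2$, we must transfer the families to $\Ab_g$. A lower bound for a
refinement implies the same bound for $\Ab_g$, so we may assume the cone
decomposition is smooth. By \cite[Theorem IV.5.7(5)]{FC}, a generically principally
polarized semiabelian scheme over a normal base is pulled back from $\Ab_g$
provided its degeneration forms lie, locally on the base, in a single cone. Pull
the decomposition back to the cone complex of $\Mb_g$ by the tropical Torelli map.
The resulting subdivision defines a diagram
$$\Mb_g\xleftarrow{\ \nu\ }\widetilde\M_g\longrightarrow\Ab_g\,,$$
where $\nu$ is proper, representable, and an isomorphism over $\M_g$. The second map
pulls the universal semiabelian scheme back to the generalized Jacobian.

Let $K$ be the function field of $V$. The generic curve of the family has a
smoothing over $K[[t]]$, which lifts to $\widetilde\M_g$ by the valuative criterion.
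No field extension is needed, because $\nu$ is representable. So the generic point
of $V$ lifts to $\widetilde\M_g$. Taking its closure in
$V\times_{\Mb_g}\widetilde\M_g$ and applying Chow's lemma, we obtain a proper
birational map $V'\to V$ and a map $V'\to\Ab_g^{\geq m}$. Since $\lambda_j\cap[V']$
pushes forward to $\lambda_j\cap[V]$, the lower bounds in (ii) follow. \qed

\section{Automorphic bundles on the boundary}

\subsection{Overview}
We return to the notation of Section \ref{setup} and to rational coefficients. Near
a closed boundary stratum, the monodromy lies in a smaller group. The canonical
extensions then acquire filtrations whose quotients come from a boundary Shimura
variety. Such descriptions go back to Harris and Zucker \cite{HZ}. The version we
need is Proposition \ref{key}, and Theorem \ref{descent} follows from it by proper
descent.

\subsection{Boundary components}\label{bdry}
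We recall the standard structure theory from \cite{BB}, \cite[Chapter III]{AMRT},
and \cite{Pink}. Let $F$ be a proper rational boundary component.

\begin{enumerate}
\item[(B1)] The normalizer of $F$ is given by a parabolic $\qq$-subgroup $P_F$. Let
$W_F$ be its unipotent radical, and let $U_F$ be the center of $W_F$. Let
$G_F\subset P_F/W_F$ be the product of the $\qq$-simple factors acting nontrivially
on $F$, and let $Q_F\subset P_F$ be the preimage of $G_F$. The action on $F$ is
through a surjection $P_F\to G_F^{\mathrm{ad}}$. The image $\Gamma_F$ of
$\Gamma\cap P_F$ is neat and arithmetic.

\item[(B2)] There is an open cone $C_F\subset\Lie U_F(\rr)$, and $P_F$ is the
Jacobson--Morozov parabolic of every $N\in C_F$. In particular, $N$ determines $F$.
For rational $N\in C_F$, the centralizer satisfies $Q_F\subset Z_G(N)\subset P_F$,
and $(Z_G(N)/Q_F)(\rr)$ is compact.

\item[(B3)] The open set $D(F)=U_F(\cc)\cdot D\subset\check D$ is homogeneous under
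$Q_F(\rr)^0\,U_F(\cc)$. There is an equivariant holomorphic projection
$\pi_F:D(F)\to F$. It has a holomorphic section $\iota_F:F\to D$, equivariant for a
lift of $G_F$ to $Q_F$ over $\rr$.

\item[(B4)] Let $\Sbar$ be nonsingular, with boundary $t_1\cdots t_r=0$ in
coordinates centered at a boundary point $x$. For any branch $\Phi$ of the inverse
of $D\to S$ near $x$, the local monodromies are $\exp N_1,\ldots,\exp N_r$, where
$$N_1,\ldots,N_r\in\Lie U_{F'}(\qq)\,,\ \ \ \ N_1+\ldots+N_r\in C_{F'}$$
for a rational boundary component $F'$. The map
\begin{equation}\label{untwist}
\Psi=\exp\Big(-\sum_{a=1}^r\frac{\log t_a}{2\pi i}\,N_a\Big)\cdot\Phi
\end{equation}
extends holomorphically across the boundary with values in $D(F')$, and $\pi(x)$ is
the image of $\pi_{F'}(\Psi(x))$ in $S_{F'}$. Each open boundary stratum of $\Sbar$
maps onto a stratum of $S^*$.
\end{enumerate}

By (B3), $D$ lies in a single open $Q_F(\cc)$-orbit $O_F\subset\check D$. The maps
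in (B3) extend to equivariant algebraic maps
$$\check F\xrightarrow{\ \iota_F\ }O_F\xrightarrow{\ \pi_F\ }\check F\,,\ \ \ \
\pi_F\circ\iota_F=\mathrm{id}\,.$$
Indeed, let $R_y\subset G_F(\cc)$ and $R\subset Q_F(\cc)$ be the stabilizers of
$y\in F$ and of $\iota_F(y)$. Since both maps are holomorphic, $\Lie R_y$ lifts into
$\Lie R$, and $\Lie R$ projects into $\Lie R_y$. Parabolic subgroups are connected,
so $R_y$ lifts into $R$. The image of $R$ in $G_F(\cc)$ is then parabolic, and hence
equal to $R_y$.

\begin{lem}\label{central}
If $N\in C_F$ is rational, then $\Gamma\cap Z_G(N)\subset Q_F$.
\end{lem}

\begin{proof}
The image of $\Gamma\cap Z_G(N)$ in $Z_G(N)/Q_F$ is arithmetic, hence finite by
(B2). It is also neat, hence trivial.
\end{proof}

\begin{lem}\label{filtration}
Let $\E$ be a homogeneous bundle on $\check D$. Then $\E|_{O_F}$ has a
$Q_F(\cc)$-equivariant filtration with quotients $\pi_F^*\E_\nu$, where the $\E_\nu$
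are homogeneous bundles on $\check F$. Moreover,
$$\res_Fc(\E)=\prod_\nu c(\E_\nu)\,.$$
\end{lem}

\begin{proof}
The bundle $\E|_{O_F}$ corresponds to a representation of $R$. The kernel of
$R\to R_y$ is normal and unipotent, so it acts trivially on the quotients of a
composition series. This gives the filtration. Pulling back by $\iota_F$ gives the
formula.
\end{proof}

In particular, $\res_F$ does not depend on the choice of section in (B3).

\subsection{Canonical extensions}\label{canon}
We use Deligne's description of canonical extensions in the following form. Let $H$
be a complex linear algebraic group acting on a smooth variety $O$. Let $Y$ be a
connected complex manifold, and let $Y^\circ$ be the complement of a normal crossings
divisor.

\begin{definition}
A \emph{period map} on $(Y,Y^\circ)$ with values in $(H,O)$ consists of a
homomorphism $\pi_1(Y^\circ)\to H$ and an equivariant holomorphic map $\Phi$ from the
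universal cover of $Y^\circ$ to $O$. We require the local monodromies to be
unipotent, with logarithms $N_a$, and the local maps $\Psi$ of \eqref{untwist} to
extend holomorphically across the divisor with values in $O$.
\end{definition}

For an $H$-equivariant bundle $\E$ on $O$, the pullback $\Phi^*\E$ descends to
$Y^\circ$. The group element in \eqref{untwist} identifies it locally with
$\Psi^*\E$, and so defines an extension $\E_\Phi$ to $Y$. Multiplying $t_a$ by a unit
changes the identification by a holomorphic map to $H$, so the local extensions glue.
The construction has three properties.
\begin{enumerate}
\item[(P1)] The functor $\E\mapsto\E_\Phi$ is exact and respects tensor products.
\item[(P2)] For an equivariant map $\phi:(H,O)\to(H',O')$, we have
$(\phi^*\E)_\Phi=\E_{\phi\circ\Phi}$.
\item[(P3)] It commutes with pullback by maps of pairs
$(Y_1,Y_1^\circ)\to(Y,Y^\circ)$.
\end{enumerate}
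The first two are immediate. The third holds because each $t_a$ pulls back to a unit
times a monomial in the boundary coordinates.

Let $Y$ be projective and $(H,O)=(G(\cc),\check D)$. By (P1) and GAGA, the functor
defines an algebraic principal bundle under the stabilizer of a point of $\check D$.
We obtain a homomorphism
$$\tau_\Phi:\mathsf C^*(G)\to\CH^*(Y)\,,\ \ \ \ c(\E)\mapsto c(\E_\Phi)\,.$$
Since $\mathsf C^*(G)=\mathsf C^*(G^{\mathrm{ad}})$, it depends only on the induced
period map for $G^{\mathrm{ad}}$, up to translation by a group element.

By (B4), the uniformization of $S$ is a period map on $(\Sbar,S)$ for nonsingular
$\Sbar$. The bundles $\E_\Phi$ are then the canonical extensions of \cite{Mum,Har}, so
$\tau_\Phi=\tau_{\Sbar}$.

\subsection{Restriction to the boundary}

\begin{prop}\label{key}
Let $\Sbar$ and $\Sbar_F$ be nonsingular toroidal compactifications of $S$ and $S_F$.
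Let $Y$ be a connected smooth projective variety with morphisms
$$u:Y\to\Sbar\,,\ \ \ \ v:Y\to\Sbar_F\,.$$
Suppose that, on a dense open set, $\pi\circ u$ takes values in $S_F$ and agrees with
$v$. Then, for all $f\in\mathsf C^*(G)$,
$$u^*\tau_{\Sbar}(f)=v^*\tau_{\Sbar_F}(\res_Ff)\ \in\ \CH^*(Y)\,.$$
\end{prop}

\begin{proof}
Let $B$ be the smallest closed stratum containing $u(Y)$, with open stratum $B^\circ$.
Let $\Delta_1,\ldots,\Delta_s$ be the boundary divisors containing $B$. Choose a small
tubular neighborhood $\mathcal N$ of $B$ adapted to the boundary, so that
$\mathcal N\cap S$ is a fiber product of $s$ oriented punctured disk bundles over
$B^\circ$. The loops around $\Delta_1,\ldots,\Delta_s$ are central in
$\pi_1(\mathcal N\cap S)$.

Let $\Phi$ be the uniformization over $\mathcal N\cap S$, and let
$\exp N_1,\ldots,\exp N_s$ be the monodromies of these loops. Since $\pi(B^\circ)=S_F$,
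we can translate $\Phi$ by an element of $\Gamma$ so that
$$N_1,\ldots,N_s\in\Lie U_F\,,\ \ \ \ N=N_1+\ldots+N_s\in C_F\,.$$

We first show that $\Phi$ is a period map on $(\mathcal N,\mathcal N\cap S)$ with values
in $(Q_F(\cc),O_F)$. The monodromy group centralizes $N$, so it lies in $Q_F$ by Lemma
\ref{central}. Let $x$ be any point of $B$, and let $F'$ be given by (B4) for a branch
of $\Phi$ near $x$. Then $N\in\Lie U_{F'}$. Since $U_{F'}$ is abelian, Lemma
\ref{central} gives $\Gamma\cap U_{F'}\subset Q_F$. By Zariski density,
$U_{F'}\subset Q_F$, and therefore
$$D(F')=U_{F'}(\cc)\cdot D\subset O_F\,.$$
So $\Psi$ takes values in $O_F$ near $x$. The claim follows after shrinking
$\mathcal N$.

Next, consider the period map $\pi_F\circ\Phi$ with values in $(G_F(\cc),\check F)$. By
Lemma \ref{filtration}, (P1), and (P2), the bundle $\E_\Phi$ on $\mathcal N$ has a
filtration with quotients $(\E_\nu)_{\pi_F\circ\Phi}$. The elements $N_1,\ldots,N_s$
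map to $0$ in $\Lie G_F$. By \eqref{untwist}, $\pi_F\circ\Phi$ therefore extends across
$\Delta_1,\ldots,\Delta_s$ as a period map relative to the remaining boundary divisors.
It restricts to a period map $\Phi_F$ on $(B,B^\circ)$. By (B4), $\Phi_F$ takes values
in $F$ and lifts $\pi:B^\circ\to S_F$.

By (P3), $\E_\Phi|_B$ is filtered with quotients $(\E_\nu)_{\Phi_F}$. The filtration is
algebraic because $B$ is projective. The Whitney formula and Lemma \ref{filtration}
yield
\begin{equation}\label{onB}
\tau_{\Sbar}(f)\big|_B=\tau_{\Phi_F}(\res_Ff)\ \in\ \CH^*(B)
\end{equation}
for $f=c(\E)$, and hence for all $f$.

Finally, pullback to a blowup of $Y$ is injective, so we may assume that
$Y^\circ=u^{-1}(B^\circ)$ is the complement of a normal crossings divisor. There are two
period maps on $(Y,Y^\circ)$ with values in $(G_F^{\mathrm{ad}}(\cc),\check F)$: the
pullback of $\Phi_F$ by $u$, and the pullback of the uniformization of $S_F$ by $v$.
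Both lift the same map $Y^\circ\to\Gamma_F\backslash F$, and both have monodromy in
$\Gamma_F$. Since $\Gamma_F$ acts freely on $F$, they agree up to translation. The
result follows from \eqref{onB} and (P3).
\end{proof}

\subsection{Proof of Theorem \ref{descent}}
We use a theorem of Kimura \cite[Theorem 2.3]{Kim}: for a proper surjection $X'\to X$,
the sequence
\begin{equation}\label{kimura}
0\to\CHop(X)\to\CHop(X')\xrightarrow{\ \mathrm{pr}_1^*-\mathrm{pr}_2^*\ }
\CHop(X'\times_XX')
\end{equation}
is exact with rational coefficients.

Let $\Sbar$ be nonsingular. Let $Y$ be a projective resolution of an irreducible
component of $\Sbar\times_{S^*}\Sbar$, with projections $u_1,u_2:Y\to\Sbar$. By
\eqref{kimura}, the class $\tau_{\Sbar}(f)$ descends uniquely to $S^*$ provided
\begin{equation}\label{equalizer}
u_1^*\tau_{\Sbar}(f)=u_2^*\tau_{\Sbar}(f)
\end{equation}
for all such $Y$. If the generic point of $Y$ lies over $S$, then $u_1=u_2$. Otherwise,
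it lies over a stratum $S_F$. After a further blowup, the rational map
$\pi\circ u_1=\pi\circ u_2$ to $S_F$ extends to $v:Y\to\Sbar_F$. By Proposition
\ref{key}, both sides of \eqref{equalizer} equal $v^*\tau_{\Sbar_F}(\res_Ff)$.

We have defined $\tau_{S^*}$, which is a ring homomorphism since $\pi^*$ is injective.
Any two toroidal compactifications have a common nonsingular refinement, and pullback to
the refinement is injective. Hence $\pi^*\circ\tau_{S^*}=\tau_{\Sbar}$ for all $\Sbar$,
which proves (i).

For (ii), choose a closed stratum $B\subset\Sbar$ with $\pi(B^\circ)=S_F$. Let $Y\to B$
be a smooth projective birational model on which the rational map to $\Sbar_F$ is a
morphism. By Proposition \ref{key}, the two sides of (ii) agree after pullback by the
proper surjection $Y\to S_F^*$, so they are equal.

Both $S_F^*$ and $\pi^{-1}(j_F(S_F^*))$ are proper and surjective over $j_F(S_F^*)$. The
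equivalence in (iii) therefore follows from (ii) and the injectivity in \eqref{kimura}.
The last claim holds because the boundary is a finite union of the closed sets
$\pi^{-1}(j_F(S_F^*))$ with $F$ maximal. \qed

\section{Tautological projection}

\subsection{Proportionality}
From now on, $\Sbar$ is nonsingular. Mumford \cite{Mum} proved that the Chern forms of
invariant metrics represent, as currents on $\Sbar$, the Chern classes of the canonical
extensions.{\footnote{Compact factors of $G(\rr)$ contribute only flat unitary bundles,
which extend as such.}} The $G(\rr)^0$-invariant forms on $D$ are identified with
$H^*(\check D,\cc)$. Hence, the cohomology class of $\tau_{\Sbar}(f)$ depends only on the
image $\alpha\in H^*(\check D)$ of $f$, and
\begin{equation}\label{hm}
\int_{\Sbar}\tau(\alpha)=\gamma_S\int_{\check D}\alpha\,,\ \ \ \
\gamma_S=\frac{\chi(S)}{\chi(\check D)}\neq0\,.
\end{equation}
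By Poincar\'e duality on $\check D$, the map $\tau$ is injective. Since $\iota_{F*}$ is
adjoint to $\iota_F^*$, we also have
\begin{equation}\label{perp}
\mathsf J_\F=\mathsf I_\F^{\perp}\,.
\end{equation}

\subsection{Proof of Theorem \ref{ideals}(i)}
The set $\partial^\F$ is the union of the closed strata $B$ for which $\pi(B^\circ)=S_F$
with $F\in\F$, and every $F\in\F$ occurs. By \cite[Proposition 8.2.7]{Del}, a rational
cohomology class on a smooth variety vanishes on a complete subvariety if and only if it
vanishes on a smooth complete variety surjecting onto that subvariety. So $\tau(\alpha)$
vanishes on $\partial^\F$ if and only if it vanishes on each such $B$.

Choose a smooth projective $Y$ with a birational map $u:Y\to B$ and a surjection
$v:Y\to\Sbar_F$ as in Proposition \ref{key}. Then
$$u^*\big(\tau(\alpha)|_B\big)=v^*\tau(\iota_F^*\alpha)\,.$$
The maps $u^*$, $v^*$, and $\tau$ are injective. Hence $\tau(\alpha)|_B=0$ if and only if
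$\iota_F^*\alpha=0$. \qed

\subsection{Hecke operators}
Part (ii) is proven by averaging over Hecke correspondences. They do not act on $\Sbar$,
so we work with the intersection cohomology of $S^*$. Hecke averaging was used for
compact quotients by Venkataramana \cite{Ven}, and the relation between Chern classes and
Hecke invariants in intersection cohomology appears in work of Nair \cite{Nair}. In this
subsection and the next, we use complex coefficients.

Let $\IC$ be the intersection complex of $S^*$, normalized to restrict to the constant
sheaf on $S$, with its canonical map $\kappa:\cc\to\IC$. By the decomposition theorem
\cite{BBD}, there is a split injection
$$\sigma:\IC\to R\pi_*\cc$$
which is the identity on $S$. Since $\operatorname{Hom}(\cc,R\pi_*\cc)=\cc$, we have
$\sigma\circ\kappa=\pi^*$. Therefore,
\begin{equation}\label{kernels}
\ker\big(\kappa:H^*(S^*)\to\IH^*(S^*)\big)=\ker\big(\pi^*:H^*(S^*)\to H^*(\Sbar)\big)\,.
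\end{equation}
The same holds for every projective resolution which is an isomorphism over $S$.

By the main theorem of \cite{GP}, or by \eqref{equalizer} and cohomological descent
\cite[Proposition 8.2.5]{Del}, we can write $\tau(\alpha)=\pi^*\widetilde\alpha$ with
$\widetilde\alpha\in H^*(S^*)$. By \eqref{kernels}, the class
$\theta(\alpha)=\kappa(\widetilde\alpha)$ is independent of the lift. We obtain an
injection
$$\theta:H^*(\check D)\to\IH^*(S^*)\,,\ \ \ \ \sigma\circ\theta=\tau\,.$$
For the intersection pairing on $\IH^*(S^*)$, we have
\begin{equation}\label{pairing}
\big(\theta(\alpha),\theta(\delta)\big)
=\int_{[S^*]}\widetilde\alpha\cdot\widetilde\delta
=\gamma_S\int_{\check D}\alpha\cdot\delta\,.
\end{equation}

For $\xi\in G(\qq)_+$, let $\Gamma_\xi=\Gamma\cap\xi^{-1}\Gamma\xi$ and
$S_\xi=\Gamma_\xi\backslash D$. The identity and $\xi$ induce finite maps
$$p_1,p_2:S_\xi^*\to S^*\,.$$
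Both are \'etale over $S$, of the same degree $n$ by comparison of volumes. The direct
image of the intersection complex under $p_a$ is the intermediate extension of the local
system $p_{a*}\cc$ on $S$. So the pullback and trace maps over $S$ extend uniquely to
intersection complexes, and pullback commutes with $\kappa$. We define
$$T_\xi=\tfrac1n\,p_{1*}p_2^*:\IH^*(S^*)\to\IH^*(S^*)\,.$$
The adjoint of $T_\xi$ for the intersection pairing is $T_{\xi^{-1}}$.

\begin{lem}\label{average}
Let $A\subset\IH^*(S^*)$ be a subspace stable under all $T_\xi$. For every $z\in A$,
there is a class $\delta\in H^*(\check D)$ with
$$\theta(\delta)\in A\ \ \ \text{and}\ \ \
\big(z,\theta(\alpha)\big)=\big(\theta(\delta),\theta(\alpha)\big)\ \text{ for all }
\alpha\in H^*(\check D)\,.$$
\end{lem}

\begin{proof}
We first show that the image of $\theta$ is exactly the space of classes fixed by all
$T_\xi$.

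Choose a smooth projective compactification of $S_\xi$ with normal crossings boundary
which maps to $S_\xi^*$, and on which both $p_1$ and $p_2$ extend to morphisms to
$\Sbar$. The two pullbacks of the uniformization of $S$ differ by translation by $\xi$.
By (P3), the two pullbacks of $\tau(\alpha)$ agree. Applying \eqref{kernels} to
$S_\xi^*$, we find $p_1^*\theta(\alpha)=p_2^*\theta(\alpha)$, so
$T_\xi\theta(\alpha)=\theta(\alpha)$.

For the converse, we use Zucker's conjecture, proven in \cite{Loo,SS}: the complex of
sheaves of $L^2$-forms on $S^*$ is isomorphic to $\IC$ in the derived category,
compatibly with the de Rham isomorphism on $S$. By the uniqueness of the extensions
above, pullback and trace correspond to the usual operations on forms. The
finite-dimensional space $\IH^*(S^*)$ is thereby identified with the space of
$L^2$-harmonic forms $\eta$ on $S$, and
$$T_\xi\eta=\frac1n\sum_{\epsilon\in\Gamma_\xi\backslash\Gamma}(\xi\epsilon)^*\eta\,.$$
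We normalize $L^2$-norms by volume. The summands are forms on a common finite cover of
$S$, and each has the same norm as $\eta$. Hence,
$$\|T_\xi\eta\|\leq\|\eta\|\,.$$
By strict convexity of the norm, $T_\xi\eta=\eta$ forces $\xi^*\eta=\eta$. Rational
points are dense in $G(\rr)^0$, so a form fixed by all $T_\xi$ is $G(\rr)^0$-invariant.
The fixed space therefore has dimension at most $\dim H^*(\check D)$, and must equal the
image of $\theta$.

Now let $\mathcal H\subset A$ be the closed convex hull of the orbit of $z$ under the
monoid generated by the $T_\xi$. It contains a unique element $z_0$ of least norm. Each
$T_\xi$ preserves $\mathcal H$ and does not increase the norm, so $T_\xi z_0=z_0$. Thus,
$z_0=\theta(\delta)$ for some $\delta$. Finally,
$$\big(T_\xi w,\theta(\alpha)\big)=\big(w,T_{\xi^{-1}}\theta(\alpha)\big)
=\big(w,\theta(\alpha)\big)$$
for all $w$, so pairing with $\theta(\alpha)$ is constant on $\mathcal H$.
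\end{proof}

\subsection{Proof of Theorem \ref{ideals}(ii) and (iii)}
Suppose $\tau(\alpha)$ vanishes on $S^\F$. For $\delta\in\mathsf I_\F$, the class
$\tau(\delta)$ lifts to $H^*_c(S^\F)$ by (i), so $\tau(\alpha)\cdot\tau(\delta)=0$. By
\eqref{hm} and \eqref{perp}, we have $\alpha\in\mathsf J_\F$.

Conversely, let $\alpha\in\mathsf J_\F$. Consider
$$A=\operatorname{im}\big(\IH^*_c(S^*\smallsetminus Z)\to\IH^*(S^*)\big)\,.$$
Since $\F$ is stable under $G(\qq)_+$, we have $p_1^{-1}(Z)=p_2^{-1}(Z)$ for every $\xi$.
Hence $A$ is stable under all $T_\xi$. Let $z\in A$, and let $\delta$ be given by Lemma
\ref{average}.

The map $\sigma$ is defined on sheaves, so it sends $A$ into the image of $H_c^*(S^\F)$.
The class $\tau(\delta)=\sigma(\theta(\delta))$ therefore vanishes on $\partial^\F$, and
$\delta\in\mathsf I_\F\otimes\cc$ by (i). By \eqref{pairing} and \eqref{perp},
$$\big(z,\theta(\alpha)\big)=\gamma_S\int_{\check D}\delta\cdot\alpha=0\,.$$
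So $\theta(\alpha)$ is orthogonal to $A$. By Poincar\'e duality between
$\IH^*(S^*\smallsetminus Z)$ and $\IH_c^*(S^*\smallsetminus Z)$, the restriction of
$\theta(\alpha)$ to $S^*\smallsetminus Z$ is $0$. Applying $\sigma$ over
$S^*\smallsetminus Z$, we conclude that $\tau(\alpha)$ vanishes on $S^\F$.

Part (iii) follows from (ii), \eqref{hm}, and \eqref{perp}. \qed

\subsection{Shimura subvarieties}
The calculation of the product cycles in \cite{CMOP} by proportionality now extends to
all Shimura varieties. Let $G'\subset G$ be a connected semisimple $\qq$-subgroup with an
equivariant holomorphic embedding $D'\subset D$ of Hermitian symmetric spaces, and let
$\phi:S'\to S$ be an induced finite map of Shimura varieties.

\begin{prop}
In $\RH^*(S)$, we have
$$\taut\big(\phi_*[S']\big)=\frac{\gamma_{S'}}{\gamma_S}\cdot
\tau\big([\check D']\big)\big|_S\,.$$
\end{prop}

\begin{proof}
Choose a blowup of a nonsingular compactification of $S'$, supported in the boundary and
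again with normal crossings, on which $\phi$ extends to a morphism to $\Sbar$. By (P2),
(P3), and \eqref{hm} for $S'$,
$$\langle\phi_*[S'],\delta\rangle=\gamma_{S'}\int_{\check D'}\delta$$
for all $\delta\in\mathsf I_\F$, where $\F$ is the full boundary. By \eqref{hm} for $S$,
the right side of the asserted formula has the same pairing with $\delta$.
\end{proof}

\end{document}
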